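\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\Aut}{\mathrm{Aut}}

\title{Undecidable orbits in $\SL_3(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely generated subgroup of $\SL_3(\Z)$ with a
nonrecursive orbit in $\Z^3$. From it we obtain a finitely generated
submonoid of $\SL_3(\Z)$ with undecidable membership problem and a
$\Z^3$-by-free group with undecidable conjugacy problem.
\end{abstract}

\section*{Introduction}

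We prove the following two theorems. Matrices act on column vectors, and
$e_3=(0,0,1)$.

\begin{thm}\label{mainthm}
There exists a finitely generated free subgroup $H$ of $\SL_3(\Z)$ for
which each of the following problems is undecidable.
\begin{itemize}
\item Given $v\in\Z^3$, decide whether $v=he_3$ for some $h\in H$.
\item Given $v\in\Z^3$, decide whether the stabilizer of $v$ in $H$ is
trivial.
\item Given a linear form on $\Z^3$, decide whether it vanishes at some
point of the orbit $He_3$.
\end{itemize}
All elements of $H$ have last row $(0,0,1)$, and membership in $H$ is
decidable.
\end{thm}

\begin{thm}\label{monoidthm}
There exists a finitely generated submonoid of $\SL_3(\Z)$ whose
membership problem is undecidable.
\end{thm}

The orbits of a single automorphism can be detected. This was shown by
Kannan and Lipton \cite{KL} for $\Z^n$ and by Brinkmann \cite{Bri} for the
free group $F_n$, and the latter result is an ingredient in the solution
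of the conjugacy problem for free-by-cyclic groups \cite{BMMV}.
Bogopolski, Martino, and Ventura \cite{BMV} showed that the conjugacy
problem in an extension of $\Z^n$ or $F_n$ by a free group is equivalent
to the detection of orbits (of conjugacy classes) under the corresponding
group of automorphisms. They proved that orbits can be detected for all
finitely generated subgroups of $\Aut(F_2)$ and $\GL_2(\Z)$, but not for
all those of $\Aut(F_3)$ and $\GL_4(\Z)$, and they asked about the one
remaining case, $\GL_3(\Z)$. Theorem~\ref{mainthm} answers this question
and yields a $\Z^3$-by-free group with undecidable conjugacy problem.

The stabilizer problem goes back to Dixon \cite{Dix}. Breuillard and
Kocharyan \cite{BK} proved it undecidable in higher dimensions. Carvalho
\cite{Car} recently reached $\SL_4(\Z)$, by way of his negative solution
of the Post correspondence problem for free groups.

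The membership problem for semigroups of integer matrices was proved
undecidable by Markov \cite{Mar}. It is undecidable in dimension three if
singular matrices are allowed \cite{Pat}, it is undecidable in $\SL_4(\Z)$
\cite{Mih}, and it is decidable in $\GL_2(\Z)$ \cite{CK}. To our
knowledge, the case of $\SL_3(\Z)$ has been open; see the survey
\cite{Dong2}. The usual encoding of the Post correspondence problem is
unavailable there, because $\SL_3(\Z)$ contains no direct product of two
free monoids of rank two \cite{KNP}.

All our matrices lie in the group $\SA_2(\Z)=\Z^2\rtimes\SL_2(\Z)$ of
affine maps of $\Z^2$.\footnote{We recall, without having been able to
check a reference, that point stabilizers of free subgroups of this group
have been used to study the Howson property of $\SL_3(\Z)$. Nothing below
depends on this.} In this group, Dong \cite{Dong1} has shown that one
{\em can} decide whether a finitely generated semigroup contains the
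identity. We settle neither this identity problem nor the membership
problem for {\em subgroups} of $\SL_3(\Z)$.

The new ingredient is a way of performing division with area-preserving
maps. A suitable unipotent affine map $P$ moves points along parabolas.
For two suitably placed lines, a power of $P$ carries a point of the first
line to the second exactly when the point satisfies a congruence, and the
resulting partial map has the form $r+Nk\mapsto k$. Partial maps of this
form suffice to simulate counter machines. A group, however, also contains
all the wrong powers of $P$, and it may apply them to the wrong points. We
arrange that a point leaves the lines at the first such mistake and never
comes back. The argument for this is a variant of ping-pong that depends
on the integrality of the points and on the reversibility of the
computation.

Section~\ref{machinesec} converts counter machines into piecewise affine
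permutations. In Section~\ref{parabolasec}, we study the map $P$.
Section~\ref{tracksec} assembles copies of $P$ into a group, and
Section~\ref{orbitsec} determines how the orbits of this group meet a
line. The two theorems are deduced in Section~\ref{mainsec}, along with
an application to automorphic orbits in free groups.


\section{Counter machines and permutations}\label{machinesec}

This section combines two known ideas: Conway's encoding of counter
machines by functions of Collatz type \cite{Con}, and the tour of a
configuration tree that Lange, McKenzie, and Tapp \cite{LMT} used to make
computations reversible. We give the details because we need the result in
a specific form. A related connectivity problem on the integers appears in
Kazachkov's work on right-angled Artin groups \cite{Kaz}.

When we speak of a {\em progression} $r+N\Z$, we always assume that
$0\le r<N$. A permutation $T$ of $X=\Z\times\{0,\ldots,n\}$ is {\em
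piecewise affine} if it is given by finitely many {\em rules}
\begin{equation}\label{rule}
T(r+Nk,\,i)=(r'+N'k,\,j)\qquad(k\in\Z),
\end{equation}
with $0\le r<N$ and $0\le r'<N'$, whose domains partition $X$. Their
images then partition $X$ as well. Orbits of $T$ are two-sided.

A {\em counter machine} has finitely many counters, which hold nonnegative
integers, and finitely many states, among them an initial and a halting
state. Every nonhalting state carries one of two kinds of instruction. The
first increments a counter and leads to a specified state. The second leads
to one specified state if a counter is empty, and otherwise decrements that
counter and leads to another. For every recursively enumerable set
$W\subseteq\N$, there is a counter machine that, started with $w$ in its
first counter and the others empty, halts if and only if $w\in W$
\cite{Min}. We may assume that it empties its counters before halting.

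\begin{prop}\label{machineprop}
Let $W\subseteq\N$ be recursively enumerable. There exist a piecewise
affine permutation $T$ and primes $q,q',q_0$ such that the following are
equivalent for all $w\in\N$.
\begin{enumerate}
\item $w\in W$.
\item $(2^wq,0)$ lies in the $T$-orbit of $(q_0,0)$.
\item The $T$-orbit of $(2^wq',0)$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
Take two copies of a machine for $W$, with the same counters and disjoint
sets of states. Name the counters and states by distinct primes, the first
counter being $2$. Let $q$ and $q'$ be the initial states of the first and
second copy, and let $q_0$ be the halting state of the first copy. Let $N$
be the product of all counters and states, and choose a prime $\pi>N$. We
encode the configuration with state $z$ and counter values $c_p$ at time
$t$ by the integer $z\pi^t\prod_p p^{c_p}$.

We define a partial function $f$ on $\Z$. Suppose that $x$ is divisible by
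exactly one state $z$. If $z$ is not a halting state, we regard a counter
$p$ as empty when $p\nmid x$. The instruction at $z$ then changes some
counter $p$ by $\kappa\in\{-1,0,1\}$ and leads to some state $z'$, and we
let $f(x)=\pi z'p^\kappa x/z$. If $z=q_0$, we let $f(x)=\pi x$. In all
other cases, $f(x)$ is undefined.

The domain of $f$ is a union of distinct progressions $r_i+N\Z$,
$1\le i\le n$. On each of them, $f$ is multiplication by a rational number
greater than one whose denominator divides $r_i$ and $N$. Hence
\[
f(r_i+Nk)=r_i'+N_ik
\]
for integers $0\le r_i'<N_i$. Let $\Phi$ be the graph on the positive
integers that joins $x$ to $f(x)$ whenever $f(x)$ is defined. Two vertices
lie in the same component if and only if their forward orbits meet. Since
$f(x)>x$, a component is finite if and only if its forward orbits
terminate. Thus $w\in W$ if and only if $2^wq$ lies in the component of
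$q_0$, and also if and only if the component of $2^wq'$ is finite.

Now define $T$ on $X=\Z\times\{0,\ldots,n\}$ as follows, for
$1\le i\le n$:
\begin{align*}
T(r_i'+N_ik,\,i-1)&=(r_i+Nk,\,0),\\
T(x,\,i-1)&=(x,\,i)&&\text{if }x\notin r_i'+N_i\Z,\\
T(r_i+Nk,\,n)&=(r_i'+N_ik,\,i),\\
T(x,\,n)&=(x,\,0)&&\text{if $f(x)$ is undefined.}
\end{align*}
Both the domains and the images of these formulas partition $X$. After
splitting the second and fourth into progressions, we see that $T$ is a
piecewise affine permutation.

We claim that for $x>0$, the points $(x,0),\ldots,(x,n)$ lie in one orbit.
If $T(x,i-1)\ne(x,i)$, then $T(x,i-1)=(y,0)$ and $T(y,n)=(x,i)$ for some
$y$ with $f(y)=x$. Since $0<y<x$, the claim follows by induction on $x$.
The formulas now show that the $T$-orbit of $(x,0)$ is
$Y\times\{0,\ldots,n\}$, where $Y$ is the vertex set of the component of
$x$ in $\Phi$. The proposition follows.
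\end{proof}


\section{Detecting congruences with parabolas}\label{parabolasec}

We identify $(x,y)\in\Z^2$ with $(x,y,1)\in\Z^3$. Then $\SA_2(\Z)$ becomes
the group of matrices in $\SL_3(\Z)$ with last row $(0,0,1)$. We write
$L(h)\in\SL_2(\Z)$ for the linear part of an affine map $h$.

All points will be points of $\Z^2$. The {\em axis} is $\Z\times\{0\}$,
and the {\em slant} of a point $p=(x,y)$ off the axis is $\sigma(p)=x/y$.
We call $(x,y)$ {\em $C$-flat} if $|x|\ge C|y|$. In particular, points of
the axis are $C$-flat for all $C$.

\begin{cons}\label{passagecons}
To a progression $r+N\Z$ we associate three elements of $\SA_2(\Z)$:
\begin{gather*}
P(x,y)=(x+2N,\;y+2x+2N+1),\\
g_1(x,y)=(x+r,\;y),\qquad g_2(x,y)=(-y,\;x-Ny).
\end{gather*}
By induction, we have
\begin{equation}\label{powers}
P^m(x,y)=\bigl(x+2mN,\;y+m(2x+2mN+1)\bigr)\qquad(m\in\Z).
\end{equation}

A {\em passage} is a triple $(i,m,j)$ with $i,j\in\{1,2\}$ and $m\in\Z$,
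where $m\ne0$ if $i=j$. It acts on $\Z^2$ as $g_jP^mg_i^{-1}$. Given a
point $p$, write $g_i^{-1}(p)=(x,y)$. The passage is {\em exact at $p$} if
$i\ne j$ and $x+mN=0$, and it is {\em inexact at $p$} otherwise.
\end{cons}

\begin{lem}\label{exactlem}
Suppose that $(i,m,j)$ is exact at $p$ and takes $p$ to $p'$.
\begin{enumerate}
\item If $i=1$, then the first coordinate of $p$ lies in $r+N\Z$. If
$j=1$, then the first coordinate of $p'$ does.
\item If $p$ is off the axis, then so is $p'$, and
$|\sigma(p')+c\,\sigma(p)|\le2N$, where $c=N^{-2}$ if $i=1$ and $c=N^2$ if
$i=2$.
\end{enumerate}
The exact passages at points of the axis are precisely the following, for
$k\in\Z$: the passage $(1,-k,2)$ from $(r+Nk,0)$ to $(k,0)$, and the
passage $(2,k,1)$ from $(k,0)$ to $(r+Nk,0)$.
\end{lem}

\begin{proof}
By \eqref{powers}, the passage $(i,m,j)$ is exact at $p$ if and only if
its inverse $(j,-m,i)$ is exact at $p'$. The passage $(1,-k,2)$ is exact
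precisely at the points $p_1=(r+Nk,y)$, and it takes $p_1$ to
\[
p_2=g_2(-Nk,\;y-k)=(k-y,\;-Ny).
\]
If $y\ne0$, then $\sigma(p_1)+N^2\sigma(p_2)=N+r/y$, which has absolute
value at most $2N$. All claims follow.
\end{proof}

An inexact passage, by contrast, takes every sufficiently flat point to a
point of bounded slant. It is essential that the bound does not depend on
$m$.

\begin{lem}\label{inexactlem}
Suppose that $(i,m,j)$ is inexact at $p$ and takes $p$ to $p'$. If $p$ is
$5N$-flat, then $p'$ is off the axis and $|\sigma(p')|\le5N$.
\end{lem}

\begin{proof}
For a point $(x,y)$, let $z_1=Ny$ and $z_2=x-Ny$, so that
\[
g_1(x,y)=\Bigl(x+r,\;\frac{z_1}{N}\Bigr),\qquad
g_2(x,y)=\Bigl(\frac{z_2-x}{N},\;z_2\Bigr).
\]
If $z_1\ne0$, then $r<|z_1|$. For $l=1,2$, we therefore have the following
implications.
\begin{itemize}
\item[(A)] If $g_l(x,y)$ is $5N$-flat, then $|x|\ge4|z_l|$.
\item[(B)] If $z_l\ne0$ and $|x|\le4|z_l|$, then $g_l(x,y)$ is off the
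axis, and its slant has absolute value at most $5N$.
\end{itemize}

Now let $(x,y)=g_i^{-1}(p)$, and let $x',z_1',z_2'$ be the corresponding
quantities for $P^m(x,y)$. Put $a=mN$ and $b=x+mN$. Then $x=b-a$ and
$x'=b+a$. Since $z_1+z_2=x$, formula \eqref{powers} gives
\begin{align*}
z_1'&=z_1+a(1+2b)=-z_2+b(1+2a),\\
z_2'&=z_2+a(1-2b)=-z_1+b(1-2a).
\end{align*}
Thus $z_j'=\pm z_i+\delta$, where $\delta=a(1\pm2b)$ if $i=j$ and
$\delta=b(1\pm2a)$ if $i\ne j$. In the first case, $a\ne0$ by the
definition of a passage. In the second case, $b\ne0$ because the passage
is inexact. Every integer $c$ satisfies $|1\pm2c|\ge\max\{1,|c|\}$, so that
in both cases
\[
|\delta|\ge\max\{1,|a|,|b|\}.
\]
It follows that $|x|,|x'|\le2|\delta|$. By (A), we have
$|z_i|\le|\delta|/2$. Hence $|z_j'|\ge|\delta|/2>0$ and $|x'|\le4|z_j'|$,
and (B) applies.
\end{proof}

The linear parts of passages behave in the same way, with no exceptions.

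\begin{lem}\label{linearlem}
The linear part of any passage takes each nonzero $5N$-flat point $p$ to a
point $p'$ off the axis with $|\sigma(p')|\le5N$.
\end{lem}

\begin{proof}
We keep the notation of the preceding proof, replacing all maps by their
linear parts. Statements (A) and (B) remain valid, as we see by setting
$r=0$. By (A), we have $|x|\ge4|z_i|$, which forces $x\ne0$ because
$p\ne0$. Since $L(P^m)(x,y)=(x,y+2mx)$, we now have $x'=x$ and
\[
z_1'=z_1+2ax=-z_2+(1+2a)x,\qquad z_2'=z_2-2ax=-z_1+(1-2a)x.
\]
So $z_j'$ differs from $\pm z_i$ by a nonzero integer multiple of $x$.
Hence $|z_j'|\ge\frac34|x'|>0$, and (B) applies.
\end{proof}


\section{Tracks and their groups}\label{tracksec}

We organize several progressions by means of a graph in which every vertex
has two sides, like a switch of a train track on a surface.

\begin{defn}\label{trackdef}
A {\em track} is a finite graph with the following additional structure.
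We call its vertices {\em switches} and its edges {\em branches}. Each
branch carries a sign $\pm1$ and a progression, and its two ends are
assigned the {\em types} $1$ and $2$. An end $e$ inherits the progression
and the sign of its branch, and we denote this sign by $\epsilon_e$. We
impose the {\em switch condition}:
\begin{quote}
If two distinct ends at the same switch have the same sign, then both are
of type $1$ and their progressions are disjoint.
\end{quote}

The {\em configuration graph} of a track has a vertex $(x,v)$ for each
integer $x$ and each switch $v$. A branch with progression $r+N\Z$, whose
ends of types $1$ and $2$ lie at $v_1$ and $v_2$, contributes an edge
joining $(r+Nk,v_1)$ to $(k,v_2)$ for each $k\in\Z$.
\end{defn}

Let $U(x,y)=(x+y,y)$. The shear $U^\eta$ fixes the axis pointwise, and it
adds $\eta$ to the slant of every other point.

\begin{cons}\label{groupcons}
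Fix a track and a switch $v_0$. Let $\nu$ be the number of ends, and let
$M\ge1$ be a common multiple of the moduli of all progressions. Put
\[
C=5M,\qquad B=2C(\nu+1),\qquad\Theta=4BM^2.
\]
Number the ends from $1$ to $\nu$, and assign to the $l$-th end $e$ the
integer $\eta_e=\epsilon_e\Theta+2Cl$. Then $\eta_e$ is a multiple of $M$,
and $|\eta_e-\epsilon_e\Theta|\le B-2C$. For distinct ends $e$ and $f$, we
have
\begin{align}
2C\le|\eta_f-\eta_e|&\le B-2C&&\text{if }\epsilon_e=\epsilon_f,
\label{same}\\
\epsilon_f(\eta_f-\eta_e)&\ge2\Theta-B&&\text{if }\epsilon_e=-\epsilon_f.
\label{opposite}
\end{align}

Form a graph $\Gamma$ by subdividing each branch at its midpoint and
attaching a loop there. Let $P,g_1,g_2$ be the maps that
Construction~\ref{passagecons} associates to the progression of the
branch. We label the loop by $P$. If $e$ is the end of type $i$, we label
the edge from the midpoint towards $e$ by $U^{\eta_e}g_i$. Reversing an
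edge inverts its label.

For an edge path $\rho$ in $\Gamma$, let $h_\rho\in\SA_2(\Z)$ be the
composition of its labels, the first edge acting first. The {\em group of
the track} is
\[
H=\{h_\rho:\rho\text{ is a closed path at }v_0\}.
\]
It is finitely generated, being the image of $\pi_1(\Gamma,v_0)$ under the
homomorphism $[\rho]\mapsto h_\rho^{-1}$.
\end{cons}

Let $\rho$ be a reduced path in $\Gamma$ that begins and ends at switches.
Cutting it at the switches, we write $\rho=\rho_1\cdots\rho_k$ and call
the $\rho_j$ its {\em steps}. The step $\rho_j$ enters a branch through an
end $e_j$, winds $m_j$ times around the loop, and leaves through an end
$f_j$. Since $\rho$ is reduced, we have $m_j\ne0$ if $e_j=f_j$, so that
each step defines a passage. For the same reason, $f_j$ and $e_{j+1}$ are
distinct ends at the same switch.

Given a point $p_0$, let $p_j=h_{\rho_j}(p_{j-1})$. We call
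\[
U^{-\eta_{e_j}}(p_{j-1})\qquad\text{and}\qquad U^{-\eta_{f_j}}(p_j)
\]
the {\em entry point} and the {\em exit point} of $\rho_j$. The passage
defined by $\rho_j$ takes the former to the latter, and we call the step
exact or inexact according to the behavior of this passage at the entry
point. The exit point of $\rho_j$ is taken to the entry point of
$\rho_{j+1}$ by the shear $U^{\eta_{f_j}-\eta_{e_{j+1}}}$.

\begin{prop}\label{freeprop}
The group $H$ is isomorphic to $\pi_1(\Gamma,v_0)$ via
$[\rho]\mapsto h_\rho^{-1}$, and $L$ is injective on $H$. If $K=L(H)$ and
$t=U^{4\Theta}$, then $\langle K,t\rangle=K*\langle t\rangle$.
\end{prop}

\begin{proof}
Let $X_1$ be the set of nonzero $2\Theta$-flat points, and let $X_2$ be the
set of points that are not $2\Theta$-flat. Let $\rho$ be a nontrivial
reduced closed path at $v_0$. We follow a point of $X_1$ along $\rho$,
using the linear parts of all maps.

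Since $|\eta_e|+C<2\Theta$ for all ends $e$, the first entry point is
nonzero and $C$-flat. By Lemma~\ref{linearlem}, the first exit point is off
the axis, with slant in $[-C,C]$. Distinct ends satisfy
$|\eta_f-\eta_e|\ge2C$, so that the next entry point is again nonzero and
$C$-flat. By induction, the last exit point has slant in $[-C,C]$, and the
final shear takes it into $X_2$.

Hence $L(h_\rho)X_1\subseteq X_2$. In particular, $L(h_\rho)\ne1$, which
proves the first two claims. We also have $t^jX_2\subseteq X_1$ for all
$j\ne0$, and the ping-pong lemma yields the last claim.
\end{proof}


\section{Following orbits along paths}\label{orbitsec}

We keep the notation of Section~\ref{tracksec}. The next proposition says
that an inexact step cannot be repaired. Its proof has to allow for exact
steps at points off the axis. The switch condition ensures that long runs
of such steps keep the slant large.

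\begin{prop}\label{noreturn}
Let $\rho=\rho_1\cdots\rho_k$ be a reduced path between switches, and let
$p_0$ be a point of the axis. If some step is inexact, then
$p_k=h_\rho(p_0)$ is off the axis and $|\sigma(p_k)|>2$.
\end{prop}

\begin{proof}
We claim that, from the first inexact step on, the exit point of every step
is off the axis, and that one of the following holds. Here $s$ is the slant
of the exit point, and $f$ is the end through which the step leaves.
\begin{itemize}
\item[(a)] The step is inexact, and $|s|\le C$.
\item[(b)] The step is exact, $f$ is of type $2$, and $\epsilon_fs\ge-B$.
\item[(c)] The step is exact, $f$ is of type $1$, and $\epsilon_fs\ge B$.
\end{itemize}
Note that $\epsilon_fs\ge-B$ in all three cases.

Shears and exact passages keep a point on the axis. Hence the entry point
of the first inexact step lies on the axis, and Lemma~\ref{inexactlem}
shows that this step satisfies (a).

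Suppose that the claim holds for some step, and that the next step enters
through the end $e\ne f$. Its entry point is off the axis and has slant
\[
s'=s+\eta_f-\eta_e.
\]
We will see that $|s'|\ge C$ in every case. If the new step is inexact, it
then satisfies (a) by Lemma~\ref{inexactlem}. If it is exact, then by
Lemma~\ref{exactlem} its exit point is off the axis, with slant $s''$
satisfying
\begin{equation}\label{transfer}
|s''+cs'|\le C.
\end{equation}
Here $c\ge M^{-2}$, and $c\le1$ if $e$ is of type $1$. The new step leaves
through an end of sign $\epsilon_e$, and we have to verify (b) or (c).

First, assume that $\epsilon_e=-\epsilon_f$. Then \eqref{opposite} gives
$\epsilon_fs'\ge2\Theta-2B\ge\Theta$, so that $|s'|\ge C$. If the new step
is exact, then \eqref{transfer} yields
\[
\epsilon_es''\ge c\,\epsilon_fs'-C\ge\frac{\Theta}{M^2}-C\ge B.
\]
Thus it satisfies (b) or (c), according to the type of the end through
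which it leaves.

Now assume that $\epsilon_e=\epsilon_f$. By the switch condition, $e$ and
$f$ are of type $1$ and have disjoint progressions. In particular, the old
step satisfies (a) or (c).

If it satisfies (a), then \eqref{same} gives $C\le|s'|\le B-C$. Should the
new step be exact, it leaves through an end of type $2$, and
\eqref{transfer} gives $|s''|\le|s'|+C\le B$. So it satisfies (b).

If the old step satisfies (c), then \eqref{same} gives $|s'|\ge2C$. By
Lemma~\ref{exactlem}, the first coordinate of the old exit point lies in
the progression of $f$. The shear $U^{\eta_f-\eta_e}$ changes this
coordinate by a multiple of $M$, so that the first coordinate of the new
entry point also lies in the progression of $f$. It therefore does not lie
in the progression of $e$, and Lemma~\ref{exactlem} shows that the new step
cannot be exact.

This proves the claim. Applying it to the last step, we find that
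\[
\epsilon_f\,\sigma(p_k)=\epsilon_f(s+\eta_f)\ge\Theta-2B>2.\qedhere
\]
\end{proof}

\begin{thm}\label{trackthm}
Let $H$ be the group of a track, based at the switch $v_0$, and let
$x,x'\in\Z$.
\begin{enumerate}
\item The points $(x,0)$ and $(x',0)$ lie in the same $H$-orbit if and only
if $(x,v_0)$ and $(x',v_0)$ lie in the same component of the configuration
graph.
\item The stabilizer of $(x,0)$ in $H$ is trivial if and only if the
component of $(x,v_0)$ is a tree.
\item Every point $p$ of the orbit of $(x,0)$ that is off the axis
satisfies $|\sigma(p)|>2$.
\end{enumerate}
\end{thm}

\begin{proof}
Represent the vertex $(x,v)$ of the configuration graph by the point
$(x,0)$, located at the switch $v$. By the last statement of
Lemma~\ref{exactlem}, the exact steps starting there correspond bijectively
to the oriented edges of the configuration graph starting at $(x,v)$. Each
such step leads to the point and switch that represent the other endpoint
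of the edge.

At most one of these edges belongs to any given end at $v$. Consequently, a
sequence of exact steps is a reduced path in $\Gamma$ if and only if the
corresponding path in the configuration graph is reduced.

If $\rho$ is a reduced closed path at $v_0$ with $h_\rho(x,0)=(x',0)$, then
all its steps are exact by Proposition~\ref{noreturn}. Such paths $\rho$
therefore correspond bijectively to the reduced paths from $(x,v_0)$ to
$(x',v_0)$ in the configuration graph. By Proposition~\ref{freeprop}, they
also correspond bijectively to the elements of $H$ that take $(x,0)$ to
$(x',0)$. This proves the first two statements. A path that takes $(x,0)$
off the axis has an inexact step, so that the third statement follows from
Proposition~\ref{noreturn}.
\end{proof}


\section{Proof of the main results}\label{mainsec}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $W\subseteq\N$ be recursively enumerable but not recursive, and let
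$T,q,q',q_0$ be as in Proposition~\ref{machineprop}. We build a track with
switches $0,\ldots,n$ and one further switch $v_R$ for each rule $R$ of
$T$. If $R$ has the form \eqref{rule}, it contributes two branches, whose
ends of type $2$ both lie at $v_R$:
\begin{itemize}
\item a branch of sign $-1$ with progression $r+N\Z$ and its end of type
$1$ at $i$, and
\item a branch of sign $+1$ with progression $r'+N'\Z$ and its end of type
$1$ at $j$.
\end{itemize}
The switch condition holds at $v_R$ because the two ends there have
opposite signs. It holds at $0,\ldots,n$ because the rules have disjoint
domains and disjoint images.

The configuration graph is obtained by joining each $\xi\in X$ to $T(\xi)$
by a path of length two. Its components correspond to the orbits of $T$;
they are circles for finite orbits and lines for infinite ones. Let $H_0$
be the group of this track, based at the switch $0$. By
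Theorem~\ref{trackthm}, each of the following conditions is equivalent to
$w\in W$.
\begin{itemize}
\item The point $(2^wq,0)$ lies in the $H_0$-orbit of $(q_0,0)$.
\item The point $(2^wq',0)$ has nontrivial stabilizer in $H_0$.
\item The $H_0$-orbit of $(q_0,0)$ meets the line $y=a(x-a)$, where
$a=2^wq$.
\end{itemize}
For the last condition, note that the integer points of this line are
$(a+k,ak)$ with $k\in\Z$. For $k\ne0$, such a point has slant $1/k+1/a$,
so that it cannot lie in the orbit.

Let $H$ be the conjugate of $H_0$ by the translation that takes $(q_0,0)$
to the origin. The origin corresponds to $e_3\in\Z^3$, and integer affine
equations on $\Z^2$ correspond to linear forms on $\Z^3$. Hence all three
problems are undecidable for $H$.

By Proposition~\ref{freeprop}, the group $H$ is free and $L$ is injective
on it. To decide whether a matrix $g$ lies in $H$, we check that it lies in
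$\SA_2(\Z)$ and that $L(g)\in L(H)$. The latter is decidable because
$\SL_2(\Z)$ is virtually free. We then enumerate $H$ until we find its
unique element with linear part $L(g)$, and compare this element with $g$.
\end{proof}

From now on, $H$ denotes the group just constructed. We regard $K=L(H)$ as
a group of affine maps fixing the origin, and we write $\tau_v$ for the
translation by $v\in\Z^2$.

\begin{proof}[Proof of Theorem~\ref{monoidthm}]
Conjugation by a translation does not change linear parts, so that
Proposition~\ref{freeprop} provides $t\in\SL_2(\Z)$ with
$\langle K,t\rangle=K*\langle t\rangle$. The groups $K_j=t^jKt^{-j}$,
$j\in\Z$, then generate their free product. Let $S$ be the monoid generated
by $H$, $K_{-1}$, and $t$. It is finitely generated. It suffices to show
that $\tau_vt\in S$ if and only if $v$ lies in the $H$-orbit of the origin.

If $v=h(0)$ with $h\in H$, then $h=\tau_vk$ with $k\in K$, so that
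\[
\tau_vt=h\cdot t\cdot(t^{-1}k^{-1}t)\in S.
\]

Conversely, suppose that $\tau_vt\in S$. The linear parts of elements of
$S$ lie in $K*\langle t\rangle$. Taking exponent sums in $t$, we see that
the generator $t$ occurs exactly once in any expression for $\tau_vt$. Thus
$\tau_vt=w_1tw_2$, where $w_1$ and $w_2$ lie in
$J=\langle H,K_{-1}\rangle$. The composition
\[
H*K_{-1}\longrightarrow J\stackrel{L}{\longrightarrow}K_0*K_{-1}
\]
is an isomorphism, so that $L$ is injective on $J$. Comparing linear parts,
we obtain
\[
L(w_1)=tL(w_2)^{-1}t^{-1}\in(K_0*K_{-1})\cap(K_1*K_0)=K_0.
\]
Hence $L(w_1)\in K_0$ and $L(w_2)\in K_{-1}$, and injectivity gives
$w_1\in H$ and $w_2\in K_{-1}$. Now $\tau_v=w_1\cdot tw_2t^{-1}$, and the
second factor fixes the origin. We conclude that $v=w_1(0)$.
\end{proof}

\begin{cor}
The group $\Z^3\rtimes H$ is an extension of $\Z^3$ by a finitely generated
free group, and its conjugacy problem is undecidable.
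\end{cor}

\begin{proof}
Two elements of $\Z^3$ are conjugate in this group if and only if they lie
in the same $H$-orbit.
\end{proof}

The second problem in the next corollary was shown to be undecidable in
$\SL_5(\Z)$ in \cite{Car}.

\begin{cor}
It is undecidable whether two given finitely generated subgroups of
$\SL_3(\Z)$ intersect trivially. It is also undecidable whether a given
finitely generated subgroup of $\SL_3(\Z)$ contains a nonidentity matrix
whose upper right entry is zero.
\end{cor}

\begin{proof}
Let $a=2^wq'$ and $v=(a,0)$. The stabilizer of $v$ in $H_0$ is
$H_0\cap\tau_v\SL_2(\Z)\tau_v^{-1}$, and it is nontrivial if and only if
$w\in W$. This proves the first claim.

As in the proof of Theorem~\ref{mainthm}, the $H_0$-orbit of $v$ meets the
line $y=a(x-a)$ only in $v$. Write the elements of $H_0$ in the basis
$(0,1,0)$, $(1,a,0)$, $(a,0,1)$ of $\Z^3$. The upper right entry of $h$ is
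then zero if and only if $h(v)$ lies on this line, that is, if and only if
$h$ fixes $v$.
\end{proof}

Finally, we return to automorphic orbits in free groups. The undecidable
examples in \cite{BMV} are derived from subgroups with undecidable
membership problem. In the following example, membership is decidable and
the words involved are primitive.

\begin{cor}
Let $F_3$ be free on $a,b,c$. There exists a finitely generated subgroup
$A$ of $\Aut(F_3)$, with decidable membership problem, such that no
algorithm decides, given $x\in\Z$, whether some element of $A$ takes $c$
to $a^xc$. The same holds with $a^xc$ replaced by its conjugacy class.
\end{cor}

\begin{proof}
Let $A$ be the preimage of $H$ under the surjection
$\Aut(F_3)\to\GL_3(\Z)$. The kernel of this map is finitely generated
\cite{Mag}, so that $A$ is finitely generated. Membership in $A$ reduces to
membership in $H$.

If an element of $A$ takes $c$ to a conjugate of $a^xc$, then
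$(x,0,1)\in He_3$. Conversely, suppose that $h\in H$ takes the origin to
$(x,0)$. Lift $L(h)$ to an automorphism of $\langle a,b\rangle$, and extend
it by $c\mapsto a^xc$. The resulting automorphism of $F_3$ induces $h$, so
that it lies in $A$. For $x=2^wq-q_0$, both questions are therefore
equivalent to the question whether $w\in W$.
\end{proof}

\end{document}
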